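# Generic vector fields have no first integrals and no symmetries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Thom's conjecture for $C^1$ first integrals in every $C^r$ topology, $1\le r\le\infty$. For every finite $r$ we show that a $C^r$-generic vector field commutes with no $C^r$ vector field other than its constant multiples. In dimension at least three, we show that the $C^1$ centralizer of each nonzero time map of a $C^1$-generic flow is the flow itself.

## 1. Introduction

Let $M$ be a closed connected smooth Riemannian manifold of dimension $d\ge2$. Let $\mathfrak X^r$ be the space of $C^r$ vector fields on $M$, and write $X_t$ for the flow of $X$. A property is *generic* if it holds on a residual set.

### Previous results

**First integrals.** In an unpublished manuscript, Thom conjectured that a generic vector field has no nonconstant first integral (see [CDS] and [O, Conjecture 1]). Peixoto [Pe], Mañé (1973; see [LOS]) and, for diffeomorphisms, Hurley [H] proved this for first integrals of class $C^d$. That regularity is needed to apply Sard's theorem.

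Cresson, Daniilidis and Shiota [CDS] treated Lipschitz first integrals, for $r=1$, using a nonsmooth Sard theorem. Sard's theorem fails for general $C^1$ functions [W], so this route needs a tameness hypothesis. The later papers [LOS, O] list the case of general $C^1$ first integrals as open, even for $r=1$.

**Commuting vector fields.** Leguil, Obata and Santiago [LOS, Question 2] ask whether a $C^r$-generic vector field commutes only with its constant multiples. This is known in special classes, such as $C^\infty$ Axiom A fields with strong transversality [S] and $C^1$ divergence-free fields [BV]. The best general result is [LOS, Theorem B]: for $C^1$-generic $X$, every commuting $C^1$ field is $uX$ for some continuous first integral $u$.

**Commuting diffeomorphisms.** Obata [O, Question 2] asks whether every $C^1$ diffeomorphism commuting with a $C^1$-generic flow is a time map of that flow. He proves this for generic fields with finitely many sinks and sources and countably many chain recurrence classes. This covers surfaces.

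### New results

**Theorem A.** *Let $1\le r\le\infty$. For generic $X\in\mathfrak X^r$, every $u\in C^1(M)$ with $Xu=0$ is constant. For generic $f\in\mathrm{Diff}^r(M)$, every $u\in C^1(M)$ with $u\circ f=u$ is constant.*

**Theorem B.** *Let $1\le r<\infty$. For generic $X\in\mathfrak X^r$, every $Z\in\mathfrak X^r$ with $[X,Z]=0$ is a constant multiple of $X$.*

**Theorem C.** *Let $d\ge3$. For generic $X\in\mathfrak X^1$, if a $C^1$ diffeomorphism $g$ commutes with $X_a$ for some $a\ne0$, then $g=X_s$ for some $s\in\mathbb R$.*

Theorem B answers the genericity question of [LOS] for $C^r$ centralizers, for all finite $r$. Theorem C answers Obata's question in all remaining dimensions, and assumes commutation with only one time map. We make no claim about merely continuous first integrals, or about Theorem B for $r=\infty$.

The method comes from the theorem of Bonatti, Crovisier and Wilkinson on centralizers of $C^1$-generic diffeomorphisms [BCW1, BCW2]. We use two of their ideas. A Baire argument makes a symmetry of a generic system persist under perturbation, and a symmetry bounds the distortion of Jacobians. For Theorem A we apply the persistence idea to first integrals, and replace Sard's theorem by a Jacobian estimate on a wandering tube.

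### Standard facts

A *critical element* is a zero or a periodic orbit. We use the following results.

* **(F1)** For generic $X\in\mathfrak X^r$, all critical elements are hyperbolic (Kupka–Smale; see [PM]). Such a field has finitely many zeros, and finitely many periodic orbits of period below any given bound.
* **(F2)** For generic $X\in\mathfrak X^1$, the critical elements are dense in the nonwandering set [Pu].
* **(F3)** Analytic subsets of Polish spaces have the Baire property [K]. Hence a nonmeager analytic set is residual in some nonempty open set.
* **(F4)** An upper semicontinuous map from a Baire space to the nonempty compact subsets of a compact metric space is continuous at generic points (see [BCW1]).

Let $m$ be the Riemannian volume, and put
$$J^X_t(x)=\log|\det DX_t(x)|=\int_0^t\operatorname{div}X(X_sx)\,ds .$$

## 2. First integrals

The following lemma produces a "closed lightning bolt", a notion from the theory of sums of function algebras [MO].

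**Lemma 1.** *Let $O\subset\mathbb R^n$ be open and nonempty, with $n\ge1$. Let $A_+,A_-\subset C^1(O)$. Suppose that, for each sign and at each point, the differentials of the members of $A_\pm$ span a space of dimension less than $n$. Then there is a nonzero finitely supported signed measure $\nu$ on $O$ such that $\int a\,d\nu=0$ for all $a\in A_+\cup A_-$.*

*Proof.* Take a point where the span of the differentials of $A_+$ has maximal dimension $k<n$. Choose $a_1,\dots,a_k\in A_+$ with independent differentials there, and complete them to local $C^1$ coordinates. By maximality, every member of $A_+$ is locally independent of the last coordinate. Let $\theta_s^+$ be translation by $s$ in that coordinate. Repeat the construction for $A_-$ inside this chart.

Near some point $y_0$ we now have two continuous local flows $\theta^\pm$. Their trajectories are injective, and $\theta^\pm$ preserves every member of $A_\pm$. For small $s\in\mathbb R^{n+1}$, put $y_0(s)=y_0$ and
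$$y_j(s)=\theta^{\pm}_{s_j}(y_{j-1}(s)),\qquad 1\le j\le n+1,$$
using $+$ for odd $j$ and $-$ for even $j$.

Choosing the $s_j$ successively, we find a parameter for which these $n+2$ points are distinct. For $s$ in a neighborhood of that parameter, the points $y_j(s)$ stay in fixed pairwise disjoint sets. By invariance of domain, $s\mapsto y_{n+1}(s)\in\mathbb R^n$ is not injective on this neighborhood. Choose $s\neq s'$ in it with $y_{n+1}(s)=y_{n+1}(s')$, and put
$$\nu=\sum_{j=0}^{n+1}(-1)^j\big(\delta_{y_j(s)}-\delta_{y_j(s')}\big).$$
At the first $j$ with $s_j\ne s_j'$ we have $y_j(s)\ne y_j(s')$. Thus $\nu\ne0$.

Given $a\in A_+\cup A_-$, let $b_j=a(y_j(s))-a(y_j(s'))$. Then $b_0=b_{n+1}=0$, and $b_j=b_{j-1}$ for all $j$ of one parity. Hence $\int a\,d\nu=\sum(-1)^jb_j=0$. ∎

**Proposition 2.** *Let $X\in\mathfrak X^1$ have finitely many zeros. No nonempty open set $B\subset M$ has the following property.*

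$(*)$ *For every $x\in B$ and every neighborhood $V$ of $x$, there is $w\in C^1(M)$ with $Xw\ge0$ on $M$, $Xw(x)>0$, and $Xw=0$ outside $V$.*

*Proof.* Suppose that $B$ satisfies $(*)$. Put $n=d-1$.

*Step 1: a wandering section.* Take one function $w$ given by $(*)$. There are an open $n$-disc $\Sigma_0$ transverse to $X$ and constants $c,\ell>0$ such that $(y,t)\mapsto X_ty$ embeds $\Sigma_0\times[-\ell,\ell]$ in $B\cap\{Xw>c\}$.

Two times at which a trajectory meets $\Sigma_0$ differ by more than $\ell$. During the time $\ell$ after each meeting, $w$ increases by at least $c\ell$. Since $w$ is bounded and nondecreasing along trajectories, the number of meeting times is bounded uniformly over all trajectories.

Choose $y_0\in\Sigma_0$ whose trajectory maximizes this number. It is not periodic, so its meeting points are distinct. By transversality, each of these meetings persists for $y\in\Sigma_0$ near $y_0$. By maximality, such a $y$ has no other meetings. Hence a small disc $\Sigma\subset\Sigma_0$ around $y_0$ satisfies $X_t\Sigma\cap\Sigma=\emptyset$ for all $t\ne0$. Therefore
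$$\Psi:\Sigma\times\mathbb R\to M,\qquad \Psi(y,t)=X_ty,$$
is an injective local $C^1$ diffeomorphism.

*Step 2: a rank bound.* Let $\mathcal W$ be the set of $w\in C^1(M)$ with $Xw=0$ outside $\Psi(\Sigma\times(0,\ell))$. For $w\in\mathcal W$ and $y\in\Sigma$, put $w_-(y)=w(y)$ and $w_+(y)=w(X_\ell y)$. Then
$$w(X_ty)=w_-(y)\quad(t\le0),\qquad w(X_ty)=w_+(y)\quad(t\ge\ell).$$
We claim that the families $A_\pm=\{w_\pm:w\in\mathcal W\}$ satisfy the hypothesis of Lemma 1. The two signs are symmetric, so consider $A_+$.

If the claim fails, there are $F\in\mathcal W^n$ and a disc $\Sigma'\subset\Sigma$ on which $F_+$ is injective and $|\det DF_+|\ge c_1>0$. For $y\in\Sigma'$ and $t\ge\ell$, let $v_i$ be the orthogonal projection of $\partial_{y_i}\Psi(y,t)$ to $X^\perp$. Since $DF$ annihilates $X$ at this point, $DF(v_i)=\partial_iF_+(y)$. It follows that $|v_1\wedge\dots\wedge v_n|\ge c_2:=c_1\|DF\|_\infty^{-n}$, and so
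$$|\det D\Psi(y,t)|\ge c_2|X(X_ty)|.$$
As $\Psi$ is injective,
$$c_2\int_{\Sigma'}\int_\ell^\infty|X(X_ty)|\,dt\,dy\le m(M)<\infty .$$
Thus the forward trajectory of almost every $y\in\Sigma'$ has finite length. It converges to a zero $\sigma$ of $X$, and $F_+(y)=F(\sigma)$. There are finitely many zeros, which contradicts the injectivity of $F_+$. This proves the claim.

*Step 3: the contradiction.* Lemma 1 gives a nonzero finitely supported measure $\nu$ with $\int(w_+-w_-)\,d\nu=0$ for all $w\in\mathcal W$. Let $y_*$ be an atom of $\nu$, and let $\Sigma''\subset\Sigma$ be a neighborhood of $y_*$ containing no other atom.

Apply $(*)$ with $x=\Psi(y_*,\ell/2)$ and $V=\Psi(\Sigma''\times(0,\ell))$. We obtain $w\in\mathcal W$ for which
$$(w_+-w_-)(y)=\int_0^\ell Xw(X_ty)\,dt$$
is positive at $y_*$ and zero at every other atom. Its integral against $\nu$ is nonzero, a contradiction. ∎

### Proof of Theorem A

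Fix a countable base of nonempty open sets of $M$. Fix also a finite family of smooth vector fields that spans every tangent space and is closed under change of sign. Every nonconstant $u\in C^1(M)$ satisfies $Eu>0$ on $\overline B$ for some $B$ in the base and some $E$ in the family. It therefore suffices to treat one pair $(B,E)$.

Choose a countable family $\mathcal F$ of smooth functions $\varphi\ge0$ supported in $B$, closed under $\varphi\mapsto\varphi/2$. We require that, for each $x\in B$ and each neighborhood $V$ of $x$, some $\varphi\in\mathcal F$ is supported in $V$ and positive at $x$.

*Vector fields.* We must show that
$$S=\{X\in\mathfrak X^r:\ \exists\,u\in C^1(M),\ Xu=0,\ Eu>0\text{ on }\overline B\}$$
is meager. It is the projection of a Borel subset of $\mathfrak X^r\times C^1(M)$, so it is analytic. If it is not meager, (F3) gives a nonempty open set $U$ with $U\setminus S$ meager.

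Choose $X\in U$ with finitely many zeros, outside the meager set
$$\bigcup_{\varphi\in\mathcal F}\big((U\setminus S)-\varphi E\big).$$
Given $x\in B$ and a neighborhood $V$ of $x$, take $\varphi\in\mathcal F$ supported in $V$, positive at $x$, and so small that $X+\varphi E\in U$. Then $X+\varphi E\in S$. If $u$ is a corresponding first integral, $w=-u$ satisfies
$$Xw=\varphi\,Eu .$$
Thus $B$ satisfies $(*)$, contrary to Proposition 2.

*Diffeomorphisms.* Define $S\subset\mathrm{Diff}^r(M)$ in the same way, using $u\circ f=u$. Suppose that $S$ is residual in a nonempty open set $U$. Let $h_\varphi$ be the time-one map of $\varphi E$. Right translations are homeomorphisms of $\mathrm{Diff}^r(M)$. So there is $f\in U$ such that $fh_\varphi\in S$ whenever $\varphi\in\mathcal F$ and $fh_\varphi\in U$.

If $u$ is a corresponding first integral of $fh_\varphi$, then $w=-u$ satisfies
$$w\circ f-w=u-u\circ h_\varphi^{-1}.\tag{1}$$
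This function is nonnegative, positive where $\varphi>0$, and zero outside $\operatorname{supp}\varphi$.

In particular, the number of visits of an orbit to some nonempty open subset of $B$ is uniformly bounded. Maximizing this number as in Step 1 gives a coordinate ball $O\subset B$ with pairwise disjoint iterates.

For each $w\in C^1(M)$ with $w\circ f=w$ outside $O$, put $w_-=w|_O$ and $w_+=w\circ f|_O$. Then $w_\pm=w\circ f^{\pm k}|_O$ for all $k\ge1$. Suppose that $d$ of the functions $w_\pm$, of the same sign, had independent differentials somewhere. Then $|\det Df^{\pm k}|$ would have a positive lower bound on a smaller ball, independent of $k$. This contradicts $\sum_k m(f^kO)\le m(M)$.

Lemma 1 therefore gives a nonzero finitely supported measure annihilating every $w_+-w_-$. Choosing $\varphi$ in (1) positive at one atom and supported away from the others gives a contradiction. ∎

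### Functions defined away from the zeros

Write $M'=\{x:X(x)\ne0\}$. This set is connected when $X$ has finitely many zeros.

**Lemma 3.** *Let $X\in\mathfrak X^1$ have finitely many zeros. Let $\mathcal G$ be a set of time maps of $X$ such that every $\mathcal G$-invariant $C^1$ function on $M$ is constant. Let $\tau:M'\to[-\infty,\infty]$ be continuous, $\mathcal G$-invariant, and $C^1$ where finite. Suppose that the finite cluster values of $\tau$ at the zeros of $X$ lie in a closed discrete set $\Delta\subset\mathbb R$. Then $\tau$ is constant.*

*Proof.* Otherwise the range of $\tau$ contains an open interval disjoint from $\Delta$. Let $\vartheta\ne0$ be smooth and compactly supported in that interval. The function $\vartheta\circ\tau$ vanishes near the zeros of $X$ and near the points where $\tau$ is infinite. Its extension by zero is a nonconstant $\mathcal G$-invariant $C^1$ function on $M$, a contradiction. ∎

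## 3. Proof of Theorem B

For $p\in M$, $\omega\in\Lambda^2T_p^*M$ and $K\in\mathbb N$, let $S(p,\omega,K)$ be the set of $X\in\mathfrak X^r$ for which some $Z\in\mathfrak X^r$ satisfies
$$[X,Z]=0,\qquad \|Z\|_{C^r}\le K,\qquad \omega(X(p),Z(p))\ge1 .$$
We first show that this set is nowhere dense. Suppose instead that it is dense in a nonempty open set $U$.

*Step 1: a symmetry gives the Jacobian an extra derivative.* If $[X,Z]=0$, the flows commute. For all $T$ and $s$, therefore,
$$J_T^X(Z_sp)-J_T^X(p)=J_s^Z(X_Tp)-J_s^Z(p).$$
The derivative in $s$ of the right side is $\operatorname{div}Z(Z_sX_Tp)-\operatorname{div}Z(Z_sp)$. Hence $s\mapsto J_T^X(Z_sp)$ is $C^r$, and its $r$-th derivative is bounded in terms of $K$. Moreover, on a fixed small interval and in a fixed chart, the curve $s\mapsto Z_sp$ is bounded in $C^{r+1}$ in terms of $K$.

Now let $X\in U$ be smooth. Approximate it by fields $X^j\in S(p,\omega,K)$, with corresponding fields $Z^j$. Along a subsequence, the curves $s\mapsto Z^j_sp$ converge in $C^r$ to a curve $c$. The functions $s\mapsto J_T^{X^j}(Z_s^jp)$ converge uniformly to the $C^r$ function $J^X_T\circ c$. The bound on their $r$-th derivatives passes to the limit, by taking $r$-th finite differences.

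Thus there is a constant $C$ such that, for every smooth $X\in U$ and every $T>0$, some curve $c$ satisfies
$$c(0)=p,\quad \|c\|_{C^r}\le C,\quad \omega(X(p),c'(0))\ge1,\quad |(J_T^X\circ c)^{(r)}(0)|\le C.\tag{2}$$

*Step 2: destroying the bound.* Fix a smooth $X\in U$. By (2), the covector $\xi=\omega(X(p),\cdot)$ is nonzero, and in particular $X(p)\neq0$. Since $\xi(X(p))=0$, there are smooth flow-box coordinates $z=(t,y)$ centered at $p$, with $X=\partial_t$ and $dy_1(p)=\xi$.

Fix a small $T>0$ and choose:

* $\beta\in C_c^\infty((0,T))$ with $\int\beta=1$;
* a smooth cutoff $\chi(y)$ with small support, equal to $1$ near $0$;
* $h\in C_c^\infty(\mathbb R)$ with $h(v)=v^{r+1}$ near $0$.

Define
$$Y^\lambda=\lambda^{-r-1/2}\beta(t)\chi(y)h(\lambda y_1)\,\partial_{y_1}.$$
Then $\|Y^\lambda\|_{C^r}=O(\lambda^{-1/2})$, so $X+Y^\lambda\in U$ for large $\lambda$.

For fixed $\lambda$, near the axis $y=0$ we have
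$$Y^\lambda=\lambda^{1/2}\beta(t)y_1^{r+1}\partial_{y_1},\qquad \operatorname{div}Y^\lambda=(r+1)\lambda^{1/2}\beta(t)y_1^r+O(|y|^{r+1}).$$
The trajectories of $X$ and $X+Y^\lambda$ starting at $z$ near $0$ differ by $O(|z|^{r+1})$ during the times $[0,T]$. Consequently
$$J_T^{X+Y^\lambda}(z)=J_T^X(z)+(r+1)\lambda^{1/2}y_1^r+O(|z|^{r+1}).$$
Let $c_\lambda$ be the curve given by (2) for $X+Y^\lambda$. Since $Y^\lambda(p)=0$, we have $\xi(c_\lambda'(0))\ge1$. The last expansion gives
$$(J_T^{X+Y^\lambda}\circ c_\lambda)^{(r)}(0)-(J_T^X\circ c_\lambda)^{(r)}(0)=(r+1)!\,\lambda^{1/2}\,\xi(c_\lambda'(0))^r .$$
The first term on the left is bounded by (2). The second is bounded because $J_T^X$ is a fixed smooth function and $\|c_\lambda\|_{C^r}\le C$. The right side tends to infinity with $\lambda$. This contradiction shows that $S(p,\omega,K)$ is nowhere dense.

*Step 3: from collinear to constant.* Let $p$ range over a countable dense subset of $M$, let $\omega$ range over a countable dense subset of $\Lambda^2T_p^*M$, and let $K$ range over $\mathbb N$. A generic $X$ lies outside all the resulting sets, has hyperbolic zeros, and satisfies Theorem A.

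Let $Z\in\mathfrak X^r$ commute with such an $X$. Then $X\wedge Z=0$ everywhere. So $Z=\tau X$ on $M'$, where $\tau$ is $C^1$ and $X\tau=0$.

At a zero $\sigma$ of $X$, the commutation relation gives $DX(\sigma)Z(\sigma)=0$, so $Z(\sigma)=0$. Suppose that $x_j\to\sigma$ and $\tau(x_j)\to s\in\mathbb R$. In a chart centered at $\sigma$, divide $Z(x_j)=\tau(x_j)X(x_j)$ by $|x_j|$ and pass to a subsequence. This gives $DZ(\sigma)v=sDX(\sigma)v$ for a unit vector $v$. Hence $s$ is an eigenvalue of $DX(\sigma)^{-1}DZ(\sigma)$.

There are finitely many such values, so $\tau$ is constant by Lemma 3. ∎

## 4. Proof of Theorem C

Write $\|Y\|_0=\sup|Y|$ and $\|Y\|_1=\max(\|Y\|_0,\sup\|\nabla Y\|)$.

### 4.1. Lipschitz symmetries

Following [BCW1], we enlarge the centralizer to gain compactness. For an integer $K\ge2$, let $\mathcal L_K$ be the space of pairs $(a,g)$, where $a\in[1/K,K]$ and $g$ is a homeomorphism such that $g$ and $g^{-1}$ are $K$-Lipschitz. With the uniform metric, $\mathcal L_K$ is compact. Put
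$$\mathcal Z_K(X)=\{(a,g)\in\mathcal L_K:\ gX_a=X_ag\}.$$

If $C^1$ fields $X^j$ converge *uniformly* to a $C^1$ field $X$, their flows converge uniformly for bounded times, by Gronwall's inequality. Hence limits of elements of $\mathcal Z_K(X^j)$ lie in $\mathcal Z_K(X)$. By compactness:

**(U)** An open subset of $\mathcal L_K$ that contains $\mathcal Z_K(X)$ also contains $\mathcal Z_K(X+Y)$ for every $C^1$ field $Y$ with $\|Y\|_0$ small enough.

In particular, by (F4), $\mathcal Z_K$ is continuous in the $C^1$ topology at generic $X$.

We also have the distortion bound
$$|J_t^X(gx)-J_t^X(x)|\le2d\log K\qquad\text{for }(a,g)\in\mathcal Z_K(X),\ t\in a\mathbb Z,\ x\in M.\tag{3}$$
Indeed, $g^{\pm1}$ multiply volumes by at most $K^d$. For a ball $A$, the ratio $m(X_tgA)/m(gA)=m(gX_tA)/m(gA)$ is therefore within a factor $K^{2d}$ of $m(X_tA)/m(A)$. Shrinking $A$ to $x$ gives (3).

### 4.2. Marking orbit segments

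The next lemma is a finite-time version of the unbounded distortion property of [BCW1]. The time $T$ does not depend on the field or on the point.

**Lemma 4.** *Given $K$ and $\varepsilon>0$, there is $T>0$ with the following property. Let $X\in\mathfrak X^1$, and suppose that $t\mapsto X_tp$ is injective on $[-T,T]$, with image $\Gamma$. Let $W$ be a neighborhood of $\Gamma$, and let $\delta>0$. Then there is $Y\in\mathfrak X^1$ supported in $W$, with $\|Y\|_1\le\varepsilon$ and $\|Y\|_0<\delta$, such that*
$$\operatorname{dist}(gp,\Gamma)<\delta\quad\text{for all }(a,g)\in\mathcal Z_K(X+Y).$$

*Proof.* Put $L=2+16d(\log K)/\varepsilon$ and $T=L+K$. Choose $\beta\in C_c^\infty((0,L))$ with $0\le\beta\le1$ and $\int\beta\ge L-1$. Then
$$\kappa:=\frac\varepsilon4\int\beta>4d\log K .$$

The curve $t\mapsto X_tp$ is $C^2$. Choose a $C^1$ orthonormal normal frame $e_1,\dots,e_{d-1}$ along it. For $t\in[0,L]$ and small $y\in\mathbb R^{d-1}$, the map
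$$\Phi(t,y)=\exp_{X_tp}\Big(\sum y_ie_i(t)\Big)$$
gives $C^1$ tubular coordinates. The field $N=\partial\Phi/\partial y_1$ is $C^1$, since $\exp$ is smooth. On the axis $y=0$ we have $|N|=1$ and $\|dy\|=1$.

Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ near $0$ and to $0$ on $[1,\infty)$, with $|\chi'|\le2$. For small $\rho>0$, put
$$Y^\rho=\frac\varepsilon4\,\beta(t)\,\chi(|y|/\rho)\,y_1N .$$
We have $|d(\chi(|y|/\rho)y_1)|\le3\|dy\|$, and the other terms of $\nabla Y^\rho$ are $O(\rho)$. Thus $\|Y^\rho\|_0\to0$ and $\|Y^\rho\|_1\le3\varepsilon/4+o(1)$ as $\rho\to0$.

The supports shrink to the piece of the axis with $t\in\operatorname{supp}\beta$. On the axis, $Y^\rho=0$ and $\operatorname{div}Y^\rho=\varepsilon\beta/4$. Hence, for small $\rho$,
$$J_t^{X+Y^\rho}(p)=J_t^X(p)+\kappa\qquad(L\le t\le T).\tag{4}$$

We claim that $Y=Y^\rho$ works for all small $\rho$. Otherwise there are $\rho_j\to0$ and $(a_j,g_j)\in\mathcal Z_K(X+Y^{\rho_j})$ with $\operatorname{dist}(g_jp,\Gamma)\ge\delta$. Choose $t_j\in a_j\mathbb Z\cap[L,T]$. Along a subsequence, $(a_j,g_j)\to(a,g)\in\mathcal Z_K(X)$ and $t_j\to t\in a\mathbb Z$.

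Since $gp\notin\Gamma$, the segment $X_{[0,T]}(gp)$ is disjoint from $X_{[0,L]}(p)$. So, for large $j$, the segment $X_{[0,T]}(g_jp)$ misses the support of $Y^{\rho_j}$. Apply (3) to $X+Y^{\rho_j}$, use (4), and let $j\to\infty$. We get
$$|J_t^X(gp)-J_t^X(p)-\kappa|\le2d\log K .$$
Together with (3) for $X$, this gives $\kappa\le4d\log K$, a contradiction. ∎

Call $g$ a *bounded shift* of $X$ if there is $T$ such that $gx\in X_{[-T,T]}(x)$ for every $x\in M$.

**Proposition 5.** *Suppose that the critical elements of $X$ are hyperbolic and that $\mathcal Z_K$ is continuous at $X$ in the $C^1$ topology. Then the pairs $(a,g)\in\mathcal Z_K(X)$ with $g$ a bounded shift are dense in $\mathcal Z_K(X)$.*

*Proof.* Fix $(a,g)\in\mathcal Z_K(X)$ and $\eta>0$. Choose $\varepsilon>0$ such that $\mathcal Z_K(X+Y)$ contains a pair within $\eta$ of $(a,g)$ whenever $\|Y\|_1\le\varepsilon$. Let $T$ be given by Lemma 4.

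Orbits have zero volume, and there are countably many critical elements. We can therefore choose a dense sequence $(p_i)$ of points on distinct noncritical orbits. Put $\Gamma_i=X_{[-T,T]}(p_i)$.

Fix $n$, and choose pairwise disjoint neighborhoods $W_1,\dots,W_n$ of $\Gamma_1,\dots,\Gamma_n$. We construct fields $Y_i$ supported in $W_i$, with $\|Y_i\|_1\le\varepsilon$ and $\|Y_i\|_0<1/n$, such that
$$\operatorname{dist}(g'p_l,\Gamma_l)<1/n\quad\text{for all }l\le i\text{ and all }(a',g')\in\mathcal Z_K(X+Y_1+\dots+Y_i).$$
At step $i$, apply Lemma 4 at $p_i$ to $X+Y_1+\dots+Y_{i-1}$, which equals $X$ on $W_i$. If $\delta<1/n$ is small enough, (U) preserves the conditions with $l<i$.

The supports are disjoint, so $X^n=X+Y_1+\dots+Y_n$ satisfies $\|X^n-X\|_1\le\varepsilon$ and $\|X^n-X\|_0<1/n$. Choose a pair in $\mathcal Z_K(X^n)$ within $\eta$ of $(a,g)$, and let $(a',g')$ be a limit point of these pairs as $n\to\infty$.

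Then $(a',g')$ lies in $\mathcal Z_K(X)$, at distance at most $\eta$ from $(a,g)$. It satisfies $g'p_i\in\Gamma_i$ for every $i$. By density and continuity, $g'x\in X_{[-T,T]}(x)$ for every $x$. ∎

### 4.3. Functions invariant under one time map

**Lemma 6.** *A generic $X\in\mathfrak X^1$ has a critical element. Moreover, for every $a\ne0$, each $X_a$-invariant $C^1$ function is constant.*

*Proof.* By (F1) and (F2), a generic field has a hyperbolic critical element. Suppose its only critical element were a periodic orbit $\gamma$. Then the nonwandering set would be $\gamma$, and $M=W^s(\gamma)=W^u(\gamma)$. This is impossible, since these manifolds have dimensions summing to $d+1<2d$.

So the fields with a hyperbolic zero or two hyperbolic periodic orbits form a dense open set. The ratio of the periods of two such orbits depends continuously on the field. It can be changed by multiplying the field by a function that is close to $1$ and equals $1$ away from one orbit. Hence a generic $X$ has a zero, or two periodic orbits whose periods have irrational ratio. Assume also that $X$ satisfies Theorem A.

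Let $u$ be $C^1$ and $X_a$-invariant. For $k\in\mathbb Z$, the $C^1$ function
$$u_k(x)=\int_0^1e^{-2\pi ikt}u(X_{at}x)\,dt$$
satisfies $u_k\circ X_s=e^{2\pi iks/a}u_k$. Thus $|u_k|^2$ is a $C^1$ first integral, and is constant.

If this constant were nonzero for some $k\ne0$, then $X$ would have no zero and all its periods would lie in $(a/k)\mathbb Z$. We have excluded this. So $u_k=0$ for $k\ne0$. Then $u=u_0$ is a first integral, and is constant. ∎

### 4.4. End of the proof

Let $d\ge3$. Take a generic $X$ that satisfies (F1) and Lemma 6 and is a continuity point of every $\mathcal Z_K$. Put $\Lambda=\|X\|_1$.

Let $g$ be a $C^1$ diffeomorphism commuting with $X_a$. We may assume $a>0$, so that $(a,g)\in\mathcal Z_K(X)$ for some $K$. By Proposition 5, there are pairs $(a_k,g_k)\to(a,g)$ in $\mathcal Z_K(X)$ such that $g_k$ is a bounded shift, with some bound $T_k$.

*Step 1: continuous shift functions.* Let $P_k$ be the union of the finitely many periodic orbits of period at most $2T_k$. For $x\in M'\setminus P_k$, there is a unique $\tau_k(x)\in[-T_k,T_k]$ with
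$$g_kx=X_{\tau_k(x)}x .$$
By uniqueness and compactness, $\tau_k$ is continuous and $X_{a_k}$-invariant.

Let $p\in P_k$. The cluster set of $\tau_k$ at $p$ lies in the finite set $\{s\in[-T_k,T_k]:X_sp=g_kp\}$. Since $d\ge3$, the point $p$ has a basis of neighborhoods $V$ with $V\setminus P_k$ connected. The cluster set is therefore connected, so it is a single point. Thus $\tau_k$ extends continuously to $M'$, with the same two properties.

*Step 2: a limit function.* Fix a compact set $Q\subset M'$ and $R>0$. Let $c>0$ be the minimum of $|X|$ on $X_{[-R,R]}(Q)$. Suppose that $x\in Q$ and $s=\tau_k(x)\in[-R,R]$. As $x'\to x$,
$$
\begin{aligned}
(c-o(1))\,|\tau_k(x')-s|&\le\operatorname{dist}(g_kx',X_sx')\\
&\le\operatorname{dist}(g_kx',g_kx)+\operatorname{dist}(X_sx,X_sx')\\
&\le(K+e^{\Lambda R})\operatorname{dist}(x,x').
\end{aligned}
$$
So the truncations of the $\tau_k$ to $[-R,R]$ are locally Lipschitz on $M'$, uniformly in $k$.

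By Arzelà–Ascoli and a diagonal argument, a subsequence of $(\tau_k)$ converges to a continuous function $\tau:M'\to[-\infty,\infty]$. The convergence is locally uniform for the compact topology of $[-\infty,\infty]$. Hence $\tau\circ X_a=\tau$, and $gx=X_{\tau(x)}x$ wherever $\tau$ is finite.

The function $\tau$ is $C^1$ where finite. Indeed, suppose $s=\tau(x_0)$ is finite, and let $\theta$ be the time coordinate of a $C^1$ flow box at $x_0$. Near $x_0$ we have
$$\tau(x)=s+\theta(X_{-s}gx)-\theta(x).$$

*Step 3: $\tau$ is finite somewhere.* Let $\gamma$ be a critical element. Reversing time if necessary, choose $x_0\in W^s(\gamma)\setminus\gamma$, and put $b(t)=\operatorname{dist}(X_tx_0,\gamma)$. There are $C,\mu>0$ with $0<b(t)\le Ce^{-\mu t}$ for $t\ge0$.

The map $g_k$ sends the point or circle $\gamma$ injectively into itself, so $g_k\gamma=\gamma$. Put $s_k=\tau_k(x_0)$. For $t\in a_k\mathbb Z$ we have $g_kX_tx_0=X_{t+s_k}x_0$, and hence $b(t+s_k)/b(t)\in[1/K,K]$.

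Each $X_s$ is $e^{\Lambda|s|}$-bi-Lipschitz and preserves $\gamma$. So for every real $t$ the same ratio lies in $[1/K',K']$, where $K'=Ke^{2\Lambda K}$. Thus $b(n|s_k|)\ge(K')^{-n}b(0)$ for all $n\ge1$. This forces $\mu|s_k|\le\log K'$. Therefore $\tau(x_0)$ is finite.

*Step 4: cluster values at the zeros.* Let $\sigma$ be a zero of $X$. Each $g_k$ fixes $\sigma$, and so does $g$. Put $A=DX(\sigma)$ and $G=Dg(\sigma)$.

Suppose that $x_j\to\sigma$ and $\tau(x_j)\to s\in\mathbb R$. In a chart centered at $\sigma$, divide $gx_j=X_{\tau(x_j)}x_j$ by $|x_j|$ and pass to a subsequence. We get $Gv=e^{sA}v$ for a unit vector $v$, so
$$\det(G-e^{sA})=0.\tag{5}$$

The invertible map $G$ commutes with $e^{aA}$, so it preserves the stable and unstable subspaces of $A$. The determinant in (5) is the product of the determinants on these subspaces, which are real analytic in $s$. The stable factor has a nonzero limit as $s\to+\infty$. The unstable factor has a nonzero limit as $s\to-\infty$. Neither vanishes identically, so the solutions of (5) form a closed discrete set.

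By Lemma 6, we can now apply Lemma 3 with $\mathcal G=\{X_a\}$. It shows that $\tau$ is constant. By Step 3, its value $s$ is finite. Hence $g=X_s$ on $M'$, and by continuity on $M$. ∎
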